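\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\MUCZ}{\mu_{\scriptscriptstyle CZ}}

\begin{document}

\title[Anosov Energy Levels]{On the Non-existence of Anosov Energy Levels
in Euclidean Space}
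\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characteristic flow of a closed hypersurface in $\R^{2n}$
is never Anosov when $n\geq 3$. The hypersurface is not assumed to be stable
or of contact type, and the restriction on the dimension is sharp. The same
holds for displaceable hypersurfaces in a large class of symplectic manifolds
and for all hypersurfaces in uniruled manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

\subsection{Introduction}
This paper answers the question, usually attributed to Herman
(cf.~\cite{He,MP}), whether a Hamiltonian flow in $\R^{2n}$ can be Anosov on a
compact regular energy level. Such levels exist in $\R^4$; see
Example~\ref{ex:givental}. We show that there are none when $n\geq 3$. This
follows from a lower bound on the displacement energy of an Anosov
hypersurface.

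The obstructions known so far concern levels of contact type. Viterbo and
Eliashberg proved that a uniruled symplectic manifold of dimension at least six
contains no closed negatively curved Lagrangian submanifold;
see~\cite[Section 1.7]{EGH}. This is the case of geodesic flows. Macarini and
Paternain~\cite{MP} found obstructions to Anosov Reeb flows by means of
equivariant symplectic homology. The neck stretching argument of~\cite{EGH}
relies on the compactness theorem of~\cite{BEH}, which is available for stable
hypersurfaces. However, Anosov levels need not be stable (see~\cite{CFP}), and
stretching along a general hypersurface produces curves of infinite energy, the
feral curves of Fish and Hofer~\cite{FH2}. As far as we know, the question has
remained open for general levels.

Our starting point is the proof of coisotropic Maslov index rigidity by
Bator\'eo~\cite{Ba}, which builds on~\cite{Gi1,Gi2,Ke,KS}. There, a Hamiltonian
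is pinned at its maximum along a displaceable submanifold. Displacement forces a
Floer trajectory of bounded energy to end at the maximum, and the index of this
trajectory forces a non-zero Maslov index. We use pinning to obtain, near the
hypersurface, a holomorphic curve of genus zero and bounded area through any
prescribed point. To pass through a generic point, a curve needs index at least
$2n-2$. For an Anosov flow, on the other hand, the Maslov indices of its ends
cancel. The resulting dimension count is that of Viterbo and Eliashberg.

In~\cite{Ba,Gi1}, trajectories are controlled through the stability condition
and an estimate of Bolle~\cite{Bo}. The main new ingredient here is a substitute
for that estimate (Proposition~\ref{prop:area}). Apart from a bounded number of
bounded intervals, every slice of a genus zero curve in a long neck is a union
of pseudo-orbits. By shadowing, the length of such slices cannot drift, so no
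feral curves arise. Shadowing was applied to Floer trajectories, for a different
purpose, in~\cite{CGG}.

The same estimate extends the theorem of Viterbo and Eliashberg to arbitrary
Anosov hypersurfaces; see section~\ref{sec:uniruled}.

\subsection{Anosov Hypersurfaces}
Let $\Sigma$ be a closed, connected, co-orientable, smooth hypersurface in a
symplectic manifold $(W^{2n},\omega)$, $n\geq2$. Let $X$ be a non-vanishing
vector field on $\Sigma$ spanning the kernel of
$\omega_\Sigma:=\omega|_\Sigma$, and let $\varphi^t$ be its flow.

\begin{Definition}
The hypersurface $\Sigma$ is \emph{Anosov} if there is a continuous invariant
splitting $T\Sigma=\R X\oplus E^s\oplus E^u$ such that $d\varphi^t|_{E^s}$ and
$d\varphi^{-t}|_{E^u}$ tend to zero exponentially and uniformly as
$t\to+\infty$.
\end{Definition}

The Anosov property is preserved by time changes. Hence it depends only on
$\Sigma$, and not on the Hamiltonian having $\Sigma$ as a regular level.

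\begin{Example}\label{ex:givental}
By a theorem of Givental~\cite{Giv}, the closed non-orientable surface of Euler
characteristic $-4$ has a Lagrangian embedding in $\R^4$. Equip it with a
hyperbolic metric. A cotangent circle bundle of small radius, placed in a
Weinstein neighborhood, is an Anosov hypersurface in $\R^4$. After rescaling, it
fits in any Darboux chart and has arbitrarily small displacement energy.
\end{Example}

\subsection{Displacement of Anosov Hypersurfaces (Main Theorem)}
Denote by $e(\Sigma)$ the displacement energy of $\Sigma$ and by $\hbar$ the
infimum of the positive values of $\omega$ on $\pi_2(W)$. In both definitions
$\inf\emptyset=\infty$.

\begin{Theorem}\label{thm:main}
Let $(W^{2n},\omega)$ be closed or convex at infinity, with $n\geq3$, and let
$\Sigma\subset W$ be an Anosov hypersurface. Then
$$
e(\Sigma)\geq\hbar .
$$
In particular, $\Sigma$ is not displaceable if $\omega$ vanishes on $\pi_2(W)$.
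\end{Theorem}

Every compact subset of $\R^{2n}$ is displaceable. Together with
Example~\ref{ex:givental}, this gives the answer to the question.

\begin{Corollary}\label{cor:main}
Let $n\geq 2$. The standard symplectic space $\R^{2n}$ contains an Anosov
hypersurface if and only if $n=2$.
\end{Corollary}

\begin{Remark}
The bundles $E^s$ and $E^u$ are not assumed to be orientable or differentiable,
and $\Sigma$ need not separate $W$. Example~\ref{ex:givental} shows that
Theorem~\ref{thm:main} fails when $n=2$.
\end{Remark}

\section{Preliminaries}
Here we fix our conventions and collect the facts about holomorphic curves and
Anosov flows which enter the proofs.

\subsection{Symplectic Manifolds and Hamiltonians}
Hamiltonians are compactly supported and $\iota_{X_H}\omega=-dH$. The Hofer norm
of $K\colon[0,1]\times W\to\R$ is
$$
\|K\|=\int_0^1(\max K_\sigma-\min K_\sigma)\,d\sigma ,
$$
and $e(\Sigma)$ is the infimum of $\|K\|$ over all $K$ whose time-one map
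displaces $\Sigma$. Almost complex structures on $W$ are tamed by $\omega$. When
$W$ is open, they are of contact type at infinity, so the maximum principle
applies.

Fix a one-form $\alpha$ on $\Sigma$ with $\alpha(X)=1$, and set
$\xi=\ker\alpha$. We do not assume that $\iota_Xd\alpha=0$, which would be the
stability condition. For small $\rho>0$, a neighborhood of $\Sigma$ is
symplectomorphic to the \emph{shell}
$$
U=[-\rho,\rho]\times\Sigma,\qquad \omega=\omega_\Sigma+d(r\alpha).
$$

A \emph{planar curve} in an open set $O$ is a non-constant proper holomorphic
map $S\to O$, where the Riemann surface $S$ is homeomorphic to a connected open
subset of $S^2$. The case $S=S^2$ is allowed.

\subsection{Holomorphic Curves in $\R\times\Sigma$}\label{sec:curves}
Equip $V=\R\times\Sigma$ with a product metric and denote by $a$ the first
coordinate. Let $L\subset TV$ be spanned by $\p_a$ and $X$, and let
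$\pi\colon TV\to TV/L\cong\xi$ be the projection. Fix an $\R$-invariant almost
complex structure $J_0$ with $J_0\p_a=X$ which preserves $\xi$ and is compatible
with $\omega_\Sigma$ there.

\begin{Definition}
An almost complex structure $J$ on $V$ is \emph{admissible} if $J\p_a=X$, the
structure induced on $TV/L$ is tamed by $\omega_\Sigma$, and $J=J_0$ outside
$(-1,1)\times\Sigma$.
\end{Definition}

Fix an admissible $J$. The letters $c$ and $C$ denote positive constants which
may depend on $J$ but not on the curve. For a $J$-holomorphic curve
$u=(f,v)\colon S\to V$, set
$$
\CE(u)=\int_S v^*\omega_\Sigma .
$$
In conformal coordinates $s+it$ we have
\begin{equation}\label{eq:basic}
\begin{gathered}
|du|^2\asymp|df|^2+|\pi du|^2,\qquad
v^*\omega_\Sigma\asymp|\pi du|^2\,ds\wedge dt,\\
|\Delta f|\leq C|\pi du|\,(|\pi du|+|df|),
\end{gathered}
\end{equation}
where $\asymp$ means comparable up to constants. Indeed, the form
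$\lambda=-da\circ J$ satisfies $\lambda(\p_a)=0$, $\lambda(X)=1$ and
$u^*\lambda=f_s\,dt-f_t\,ds$. This gives the first relation, and the second
follows from taming. The third holds because
$u^*d\lambda=\Delta f\,ds\wedge dt$ and $d\lambda(\p_a,X)=0$.

For a regular value $b$ of $f$, the \emph{flux} is
$$
T(b)=\int_{f^{-1}(b)}u^*\lambda\geq0 ,
$$
where $f^{-1}(b)$ is oriented as the boundary of $\{f\leq b\}$. Let $b<b'$ be
regular values such that $f^{-1}[b,b']$ is compact and disjoint from $\p S$. By
the coarea formula, the integral of $|df|^2$ over this set is $\int_b^{b'}T$.
Stokes' theorem and~\eqref{eq:basic} then give
$T(b')\leq T(b)+C\CE(u)+C\int_b^{b'}T$. By Gronwall's inequality,
\begin{equation}\label{eq:gronwall}
T(b')\leq\big(T(b)+C\CE(u)\big)e^{C(b'-b)} ;
\end{equation}
cf.\ the area bounds in~\cite{FH2}. We also use the following two facts.

\begin{itemize}
\item[(M)] Let $S$ be compact and connected, let $u$ be non-constant, and let
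$p\in S$ be such that $|f-f(p)|\geq1/2$ on $\p S$. Then the area of $u$ over
$\{|f-f(p)|\leq1/2\}$ is at least $c$. This is the monotonicity lemma.
\item[(P)] A holomorphic map $u\colon\C\to V$ with bounded gradient and
$\pi du=0$ has the form
$(\operatorname{Re}F,\varphi^{\operatorname{Im}F}(y))$. Here $F$ is entire with
bounded derivative, hence affine. If $u$ is non-constant, it therefore has
infinite area in every \emph{slab} $[b,b+1]\times\Sigma$.
\end{itemize}

The compactness theorem we need does not require stability.

\begin{Theorem}[\cite{Fi,FH1}]\label{thm:compact}
Let $u_k$ be planar $J$-curves in $(-N_k,N_k)\times\Sigma$, where
$N_k\to\infty$, whose areas in every compact subset of $V$ are uniformly
bounded. Then a subsequence converges in the sense of Gromov, over each member
of an exhaustion of $V$ by compact regions, to a proper nodal $J$-curve in $V$
whose components have genus zero.
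\end{Theorem}

\begin{Definition}
A \emph{finite energy sphere} is a non-constant proper $J$-curve
$u\colon\dot S\to V$, where $\dot S$ is the Riemann sphere with finitely many
(possibly no) points removed, such that $\CE(u)<\infty$ and the areas of $u$ in
all slabs are uniformly bounded.
\end{Definition}

\subsection{Anosov Flows and the Maslov Index}
From now on $\Sigma$ is Anosov. Its closed orbits are then hyperbolic, and only
finitely many have period below a given bound. We recall two further properties;
see~\cite{BW} and~\cite[Chapter 5]{FiH}.

\begin{itemize}
\item \emph{Shadowing.} For every $\delta\in(0,1)$ there is $\eps>0$ with the
following property. If $\gamma\colon\R\to\Sigma$ satisfies
$|\dot\gamma-X|\leq\eps$, then $d(\gamma(t),\varphi^{h(t)}y)\leq\delta$ for all
$t$, for some point $y$ and some function $h$ such that $h(t)-t$ is
$\delta$-Lipschitz.
\item \emph{Expansivity.} There is $\delta_0>0$ with the following property. If
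$h,h'$ are increasing homeomorphisms of $\R$ and
$d(\varphi^{h(t)}y,\varphi^{h'(t)}y')\leq\delta_0$ for all $t$, then
$\varphi^{h'(t)}y'=\varphi^{h(t)+\tau(t)}y$ for a small continuous function
$\tau$.
\end{itemize}

In the second statement $h'-h-\tau$ is constant, because the stabilizer of $y$
in $\R$ is discrete. In particular, $h'-h$ is bounded.

\begin{Lemma}\label{lem:shadow}
There is $\eps_0>0$ such that every smooth family of loops
$\gamma_b\colon\R/\Z\to\Sigma$, $b\in[0,1]$, with $\alpha(\dot\gamma_b)>0$ and
$|\pi\dot\gamma_b|\leq\eps_0\,\alpha(\dot\gamma_b)$ satisfies
$$
\int_{\gamma_1}\alpha\leq2\int_{\gamma_0}\alpha .
$$
\end{Lemma}

\begin{proof}
Let $\delta=\min(1,\delta_0)/3$, and let $\gamma$ be a loop of the family.
Parametrize it so that $\alpha(\dot\gamma)=1$, apply shadowing, and return to
the original parameter. If $\eps_0$ is small, we obtain $y$ and $h$ with
$d(\gamma(t),\varphi^{h(t)}y)\leq\delta$ for all $t\in\R$ and
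$$
(1-\delta)\int_\gamma\alpha\ \leq\
P(\gamma):=\limsup_{t\to\infty}\frac{h(t)}t\ \leq\ (1+\delta)\int_\gamma\alpha .
$$
By expansivity, $P(\gamma)$ does not depend on the choices and takes the same
value on any two loops within distance $\delta$ of each other. Hence
$P(\gamma_0)=P(\gamma_1)$. Finally, $(1+\delta)/(1-\delta)\leq2$.
\end{proof}

The bundles $E^s$ and $E^u$ are isotropic, since the flow preserves
$\omega_\Sigma$ and contracts them. Thus $E^s$ projects to a continuous
invariant Lagrangian subbundle of $T\Sigma/\R X\cong\xi$. We normalize the
Conley--Zehnder index as in~\cite{We}.

\begin{Lemma}[cf.~\cite{MP}]\label{lem:maslov}
Let $\gamma$ be a closed orbit, not necessarily simple. In any symplectic
trivialization of $\gamma^*\xi$, the index $\MUCZ(\gamma)$ equals the Maslov
index of the loop of Lagrangian subspaces $\gamma^*E^s$.
\end{Lemma}

\begin{proof}
Since $\gamma$ is hyperbolic, $\MUCZ(\gamma)$ equals its mean index~\cite{SZ}.
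The mean index and the Maslov index change by the same amount under a change of
trivialization, and both double when $\gamma$ is traversed twice. We may
therefore assume that $\gamma^*E^s$ is orientable and is constant in the
trivialization. Its Maslov index is then zero. So is the mean index, because the
linearized flow preserves a fixed Lagrangian subspace; see~\cite[Appendix]{Ba}.
\end{proof}

The lemma has the following consequence, which is proved in
section~\ref{sec:appendix}. This is the only place where $n\geq3$ is used.

\begin{Proposition}\label{prop:generic}
If $n\geq3$, there exist an admissible $J$ and a point
$x_0\in(-1,1)\times\Sigma$ which lies on no finite energy sphere.
\end{Proposition}

\section{Proof of the Main Theorem}

\subsection{Pinned Curves}
The next proposition is a version of the pinning argument of~\cite{Ba,Gi1,KS} in
which the Hamiltonian is constant on a whole shell. We prove it directly, in the
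manner of~\cite{Ke}, using Sikorav's shortening of Hamiltonian paths~\cite{Si}.

\begin{Proposition}\label{prop:pinned}
Suppose that a shell $U$ is displaced by a Hamiltonian $K$ with $\|K\|<\hbar$.
Then, for every tame $J$ on $W$ and every $x\in\Int U$, there is a planar
$J$-curve in $\Int U$ through $x$ of symplectic area at most $\|K\|$.
\end{Proposition}

\begin{proof}
\emph{Step 1: a family of Hamiltonians.}
Let $\psi_\sigma$ be the flow of $K$. We may assume that $K_\sigma=0$ for
$\sigma$ near $1$. Choose $H\colon W\to[0,1]$ equal to $1$ near $U$ such that
$H$ and $H'=H\circ\psi_1^{-1}$ have disjoint supports.

Fix $m>2\|K\|$. Choose functions $\beta_1,\beta_2\geq0$ on $S^1=\R/\Z$,
supported in disjoint arcs, each with integral $m/2$. Let
$\chi\colon S^1\to[0,1]$ be $0$ on the first arc, $1$ on the second, and
monotone on each of the two arcs in between. Let $q$ be a primitive of
$\beta_1-\beta_2$ on $S^1$. Finally, let $\mu\colon[1,2]\to[0,1]$ vanish near
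$1$ and satisfy $\mu(2)=1$. Define
\begin{align*}
P_\sigma&=\beta_1H+\beta_2\,H\circ\psi_\sigma^{-1},&
Q_\sigma&=\chi K_\sigma,& \sigma&\in[0,1],\\
P_\sigma&=\beta_1H+\big((1-\mu)\beta_2+\mu\beta_1\big)H',&
Q_\sigma&=\mu'qH',& \sigma&\in[1,2].
\end{align*}
A direct computation shows that
\begin{equation}\label{eq:curv}
\p_\sigma P-\p_tQ+dP(X_Q)=
\begin{cases}-\chi'K_\sigma,&\sigma\leq1,\\ 0,&\sigma\geq1.\end{cases}
\end{equation}
Moreover, $\int_{S^1}\max_WP_\sigma\,dt$ is at most $m$, and it equals $m/2$ when
$\sigma=2$.

\emph{Step 2: the equation.}
Fix $R>0$. For $\tau\in[0,2]$, define functions $F$ and $G$ on
$\R\times S^1\times W$, smooth also in $\tau$, as follows.
\begin{itemize}
\item For $s\in[-R-2,-R-1]$, let $G=\zeta(s)P_\tau$, where $\zeta$ increases
from $0$ to $1$.
\item For $s\in[-R-1,-R]$, let $G=P_{\sigma(s)}$ and
$F=\sigma'(s)Q_{\sigma(s)}$, where $\sigma(s)$ decreases from $\tau$ to $0$.
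\item For $s\in[-R,0]$, let $G=P_0$.
\item For $s\in[0,1]$, let $G=\zeta(s)P_0$, where $\zeta$ decreases from $1$
to $0$.
\end{itemize}
Set $F=0$ and $G=0$ wherever they have not been specified. Consider
null-homotopic maps $u\colon S^2=(\R\times S^1)\cup\{\pm\infty\}\to W$ with
\begin{equation}\label{eq:floer}
u_s-X_F+J(u_t-X_G)=0,\qquad u(+\infty)=x .
\end{equation}
Their energy is non-negative and is given by
$$
E(u)=\int\omega(u_s-X_F,u_t-X_G)\,ds\,dt
=\int\big(\p_sG-\p_tF+dG(X_F)\big)(s,t,u)\,ds\,dt .
$$

Let $D=\{s\geq0\}\cup\{+\infty\}$, and let $B\subset\Int U$ be a closed ball
centered at $x$. Suppose that $u(D)\subset B$. By~\eqref{eq:curv}, the four
intervals above contribute at most $m$, $\|K\|$, $0$ and $-m$ to the energy.
Hence $E(u)\leq\|K\|<\hbar$. No bubbling can occur, so the set of such pairs
$(\tau,u)$ is compact.

When $\tau=2$, the bound improves to $E(u)\leq\|K\|-m/2<0$, so there are no such
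solutions. When $\tau=0$, it improves to $E(u)\leq0$, so $u\equiv x$. This
solution is regular: $H$ is constant near $x$, so the linearization is the
standard $\bar\p$-operator on maps $S^2\to T_xW$ vanishing at $+\infty$.

It follows that, for some $\tau$, there is a solution $u_R$ with
$u_R(D)\subset B$ and $u_R(D)\cap\p B\neq\emptyset$. Otherwise, the index one
Fredholm problem~\eqref{eq:floer} would have a compact solution set in the open
set $\{(\tau,u):u(D)\subset\Int B\}$. A small generic perturbation would turn
this set into a compact one-manifold with exactly one boundary point.

\emph{Step 3: the limit.}
As $R\to\infty$, a subsequence of $u_R$ converges on compact subsets of
$S^2\setminus\{-\infty\}$ to a map $u$ with $E(u)\leq\|K\|$ and $u(+\infty)=x$.
The set $u(D)\subset B$ meets $\p B$, so $u|_D$ is non-constant. The map $u$ is
$J$-holomorphic wherever it takes values near $U$, and its area there is at most
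$E(u)$.

Choose $s_k\to-\infty$ such that $u_t-X_{P_0}$ tends to zero in
$L^2(\{s_k\}\times S^1)$. If one of the loops $u(s_k,\cdot)$ is disjoint from
$U$, restrict $u$ to the disc $\{s\geq s_k\}\cup\{+\infty\}$. Otherwise, the
lengths of these loops tend to zero, because $X_H=0$ near $U$. The energy of $u$
on $\{s\leq s_k\}$ also tends to zero. By monotonicity, $u$ stays in the region
where $H=1$ for all sufficiently negative $s$, and hence extends holomorphically
over $-\infty$. In either case, the restriction of $u$ to the component of
$u^{-1}(\Int U)$ containing $+\infty$ is the required curve.
\end{proof}

\subsection{Area Bounds without Stability}
Fix an admissible $J$ on $V$. We first show that $f$ nearly satisfies the
maximum principle when $\CE(u)$ is small; cf.\ the action threshold
in~\cite{FH2}.

\begin{Lemma}\label{lem:depth}
There is $\eta_0>0$ such that, if $u\colon S\to V$ is a non-constant compact
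connected curve with $\CE(u)<\eta_0$, then $\p S\neq\emptyset$ and
$$
\min_{\p S}f-1<f<\max_{\p S}f+1 .
$$
\end{Lemma}

\begin{proof}
Let $M=\max f$, and suppose that $\p S$ is empty or that $f\leq M-1$ on $\p S$.
Choose a regular value $b\in(M-1,M-1/2)$. Integrating over $\{f\geq b\}$ and
using~\eqref{eq:basic}, we get
$$
\int|df|^2=-\int(f-b)\Delta f\leq C\CE(u)+\frac12\int|df|^2 .
$$
Thus the area of $u$ over $\{f\geq b\}$ is at most $C\CE(u)$. By (M), it is at
least $c$. The minimum is treated in the same way.
\end{proof}

The next lemma imposes no bound on the flux, which is essential below.

\begin{Lemma}\label{lem:annulus}
For every $\eps>0$ there is $\eta\in(0,\eta_0)$ with the following property. Let
$u\colon A\to V$ be a $J_0$-holomorphic compact annulus with $\CE(u)<\eta$.
Suppose that $f=b$ on one boundary circle and $f=b+\ell$ on the other, where
$10\leq\ell\leq16$. Then
\begin{equation}\label{eq:nearly}
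df\neq0\quad\text{and}\quad|\pi du|\leq\eps|df|
\end{equation}
wherever $b+3\leq f\leq b+\ell-3$.
\end{Lemma}

\begin{proof}
We may assume that $b=0$ and that Lemma~\ref{lem:depth} applies to $u$. Identify
$A$ conformally with $[0,\ell]\times\R/P\Z$ so that $g=f-s$ vanishes on $\p A$.
By Lemma~\ref{lem:depth}, $|g|\leq17$. Therefore
$$
\int_A|df|^2=\ell P+\int_A|dg|^2=\ell P-\int_Ag\,\Delta f
\leq\ell P+C\CE(u)+\frac12\int_A|df|^2 .
$$
By (M), the circumference $P$ is bounded below once $\eta$ is small.

Lift $u$ to the strip $[0,\ell]\times\R$. Since $P$ is bounded below, the
integral of $|\pi du|^2$ over any window $|t-t_0|\leq2$ is at most $C\CE(u)$.
Let $\chi(t)$ be a cut-off function supported in this window and equal to one
for $|t-t_0|\leq1$. Then
$$
\int\chi^2|dg|^2=-\int\chi^2g\,\Delta f-2\int\chi\chi'g\,g_t
\leq C+\frac12\int\chi^2|dg|^2 .
$$
Hence the area of $u$ over every window is bounded independently of $P$.

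Consider a sequence of such lifts $u_k$ with $\CE(u_k)\to0$, translated
arbitrarily in $t$, and assume that $\ell_k\to\ell$. By~\eqref{eq:basic},
$\Delta g_k\to0$ in $L^1$ on every window. A subsequence of $g_k$ thus converges
weakly in $W^{1,2}$, on every window, to a bounded harmonic function on the
strip with zero boundary values. This function vanishes.

No bubbling occurs in the interior of the strip. Indeed, a bubble would be a
non-constant plane of finite area with bounded gradient and $\pi du=0$, contrary
to (P). A further subsequence of $u_k$ therefore converges in
$C^\infty_{\mathrm{loc}}$ on the open strip to a map $(s,\varphi^t(y))$.

Consequently, if $\eta$ is small, then~\eqref{eq:nearly} and $|f-s|\leq1/2$ hold
for all $t$ and all $s\in[1,\ell-1]$. Apply Lemma~\ref{lem:depth} to the two
remaining subannuli. It gives $f<3$ for $s\leq1$ and $f>\ell-3$ for
$s\geq\ell-1$, which proves the lemma.
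\end{proof}

\begin{Proposition}\label{prop:area}
For every $E>0$ there is $C_E$, independent of $N\geq10$, with the following
property. Let $u$ be a planar $J$-curve in $(-N,N)\times\Sigma$ with
$$
\CE(u)\leq E,\qquad\Area\big(u|_{\{|f|\geq N-5\}}\big)\leq E .
$$
Then the restriction of $u$ to any component of $\{|f|<N-1\}$ has area at most
$C_E$ in every slab.
\end{Proposition}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $E$ and $J$. Choose
$\theta$ such that all numbers in $\theta+\Z$ are regular values of $f$. Let
$b_-$ and $b_+$ be the smallest and the largest of them in $(-N,N)$. Replace the
domain of $u$ by the component $S$ of $f^{-1}[b_-,b_+]$ which contains the given
component. By~\eqref{eq:basic}, it suffices to bound the flux $T$ of $u|_S$.

\emph{Step 1: a decomposition of $S$.}
The surface $S$ is compact, connected and planar, so every embedded circle
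separates it. Let $b\in\theta+\Z$ with $b_-<b<b_+$. Call a component of
$f^{-1}(b)$ \emph{essential} if each of its two sides contains a point with
$|f-b|\geq1$. The essential circles cut $S$ into finitely many compact
\emph{pieces}. The pieces are the vertices of a tree whose edges are the
essential circles.

The oscillation of $f$ on a piece is less than $3$. Otherwise, the piece would
contain two points with $f=b-1$ and $f=b+1$ for some $b$ as above. One of the
circles of $f^{-1}(b)$ would separate these points, and this circle would be
essential.

The number of leaves of the tree is bounded. Indeed, a leaf is one side of an
essential circle, say at level $b$. If it does not meet $\p S$, it has
$\CE\geq\eta_0$ by Lemma~\ref{lem:depth}. If it meets $\p S$, it lies in
$\{|f|\geq N-5\}$ and contains a point with $|f-b|=1/2$, so its area is at least
$c$ by (M). Hence the number of pieces of valence at least three is also
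bounded.

\emph{Step 2: good levels.}
Choose $\eps$ so small that~\eqref{eq:nearly} implies the hypothesis of
Lemma~\ref{lem:shadow} for the level circles of a $J_0$-holomorphic curve. Let
$\eta$ be given by Lemma~\ref{lem:annulus}. Call $b\in[b_-,b_+]$ \emph{bad} if
the interval $I_b=[b-8,b+8]$ satisfies one of the following conditions:
\begin{itemize}
\item $I_b$ meets $[-1,1]\cup\{b_-,b_+\}$;
\item $f^{-1}(I_b)$ meets a piece of valence at least three;
\item the restriction of $u$ to $f^{-1}(I_b)$ has $\CE\geq\eta$.
\end{itemize}
The bad levels are covered by a bounded number of intervals of bounded length.
For the second condition this follows from Step 1. For the third, there are at
most $E/\eta$ such levels with pairwise disjoint intervals $I_b$.

We claim that~\eqref{eq:nearly} holds at every point $p$ for which $b=f(p)$ is
not bad. A piece meeting $\{|f-b|<5\}$ lies in $f^{-1}(I_b)$. It is therefore
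disjoint from $\p S$ and has valence at most two. Valence zero and one are
excluded by Lemma~\ref{lem:depth}, so the piece is an annulus.

Start with a piece containing $p$, and keep adding the adjacent piece across any
boundary circle on which $|f-b|<5$. The result is an annulus
$A\subset f^{-1}(I_b)$ containing $p$. On each of its boundary circles, $f$ is
constant and $5\leq|f-b|\leq8$. By Lemma~\ref{lem:depth}, these two values of
$f$ lie on opposite sides of $b$. The claim now follows from
Lemma~\ref{lem:annulus}.

\emph{Step 3: propagation of the flux.}
Over an interval containing no bad levels, $f$ is a proper submersion. The level
circles thus form finitely many smooth families of loops, and
Lemma~\ref{lem:shadow} applies to each of them. Hence $T$ grows by at most a
factor of two over such an interval, however long the interval is.

By the area hypothesis, $T(b)$ is bounded for some regular value
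$b\in(b_-,b_-+1)$. Starting from $b$, we use~\eqref{eq:gronwall} across the
intervals covering the bad levels, and the preceding bound in between. After a
bounded number of steps, we obtain a bound on $T$ throughout $[b,b_+)$. The
remaining part $\{f\leq b\}$ has area at most $E$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We first combine Propositions~\ref{prop:generic} and~\ref{prop:area} into a
statement about a neighborhood of $\Sigma$.

\begin{Proposition}\label{prop:local}
Let $\Sigma\subset W^{2n}$ be Anosov with $n\geq3$, and let $U$ be a
sufficiently thin shell. For every $A>0$ there exist a tame almost complex
structure on $W$ and a point $x\in\Int U$ such that every planar curve in
$\Int U$ through $x$ has symplectic area greater than $A$.
\end{Proposition}

\begin{proof}
Take $J$ and $x_0$ from Proposition~\ref{prop:generic}. For $N\geq10$, identify
$[-N,N]\times\Sigma$ with $U$ by
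$$
r=\phi(a)=\rho\,\frac{\sinh a}{\sinh N}.
$$
Then $\omega=\omega_\Sigma+\phi'\,da\wedge\alpha+\phi\,d\alpha$ and
$|\phi|\leq\phi'\leq2\rho$. For a tangent vector $w$, set
$|w|_L^2=da(w)^2+\lambda(w)^2$. The forms $\alpha-\lambda$ and $d\alpha$
restrict to zero on $L$. Therefore
\begin{align*}
\omega(w,Jw)&\geq c|\pi w|^2+\phi'|w|_L^2-C\phi'|\pi w|\,(|\pi w|+|w|_L)\\
&\geq\tfrac c2|\pi w|^2+\tfrac12\phi'|w|_L^2 ,
\end{align*}
provided that $\rho$ is small, independently of $N$. So $J$ defines a tame
structure on $U$, which we extend to $W$.

Suppose that for every $N$ there is a planar curve $u_N$ in $(-N,N)\times\Sigma$
through $x_0$ of symplectic area at most $A$. We have $\phi'\geq\rho e^{-5}$ for
$|a|\geq N-5$. The inequality above thus shows that $u_N$ satisfies the
hypotheses of Proposition~\ref{prop:area}, with $E$ independent of $N$. Restrict
$u_N$ to a component of $\{|f|<N-1\}$ passing through $x_0$ and apply
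Theorem~\ref{thm:compact}. By monotonicity, some non-constant component
$u\colon S\to V$ of the limit passes through $x_0$. It is a planar curve with
$\CE(u)\leq E$ and with uniformly bounded area in all slabs.

Since $u$ is proper, $f$ tends to $+\infty$ or to $-\infty$ along each end of
$S$. By (M) and the slab bound, $S$ has finitely many ends. Furthermore, the
functions $\max(0,1-|f|/k)$ are compactly supported, tend to $1$ as
$k\to\infty$, and have Dirichlet integral $O(1/k)$. Hence every end is
conformally a punctured disc. Thus $u$ is a finite energy sphere through $x_0$,
contrary to the choice of $x_0$.
\end{proof}

Suppose now that $e(\Sigma)<\hbar$. Choose $K$ with $\|K\|<\hbar$ which
displaces $\Sigma$. It also displaces every sufficiently thin shell $U$.
Proposition~\ref{prop:pinned} then contradicts Proposition~\ref{prop:local} with
$A=\|K\|$. This proves Theorem~\ref{thm:main}.\qed

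\section{Anosov Hypersurfaces in Uniruled Manifolds}\label{sec:uniruled}
Displaceability was used only to produce curves. When the ambient manifold
supplies them, no assumption on the position of $\Sigma$ is needed.

Call a closed symplectic manifold $W$ \emph{uniruled} if there is $A>0$ such
that, for every tame $J$, every point of $W$ lies on a non-constant
$J$-holomorphic sphere of area at most $A$. By Gromov compactness, this holds
whenever $W$ has a non-zero genus zero Gromov--Witten invariant with a point
constraint in a non-zero homology class. Examples are $\C P^n$ and the products
$S^2\times W'$ with $W'$ closed.

\begin{Theorem}\label{thm:uniruled}
A uniruled symplectic manifold of dimension at least six contains no Anosov
hypersurface.
\end{Theorem}

\begin{proof}
Suppose that $\Sigma$ is Anosov. Take $U$, an almost complex structure and a
point $x$ from Proposition~\ref{prop:local}, with $A$ as above. Let $u$ be a
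holomorphic sphere through $x$ of area at most $A$. Its restriction to a
component of $u^{-1}(\Int U)$ meeting $u^{-1}(x)$ is a planar curve in $\Int U$
through $x$ of area at most $A$. This is a contradiction.
\end{proof}

Applied to a small cotangent sphere bundle of a negatively curved Lagrangian
submanifold, Theorem~\ref{thm:uniruled} gives the theorem of Viterbo and
Eliashberg.

\section{Appendix: Finite Energy Spheres without Stability}\label{sec:appendix}
The purpose of this section is to prove Proposition~\ref{prop:generic}. The
Fredholm theory of punctured curves is usually stated for contact or stable
hypersurfaces; see~\cite{Dr} and~\cite[Lectures 4--7]{We}. That hypothesis
enters through the exponential convergence at the punctures and through the form
of the asymptotic operator. We treat these two points in our setting, following
\cite{HWZ} for the first one.

\begin{Lemma}\label{lem:asymp}
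Let $u$ be a finite energy sphere, and let $(s,t)\in[0,\infty)\times\R/\Z$ be
cylindrical coordinates near a puncture. There exist $T\neq0$, $b\in\R$ and a
point $y$ with $\varphi^T(y)=y$ such that $u$ converges exponentially, with all
derivatives, to $(Ts+b,\varphi^{Tt}(y))$.
\end{Lemma}

\begin{proof}
Since $u$ is proper, we may assume that $J=J_0$ along this end. We treat the
case $f\to+\infty$; the other one is symmetric.

\emph{Step 1: convergence along subsequences.}
The gradient of $u$ is bounded. Otherwise, rescaling would produce a
non-constant plane with bounded gradient, $\pi du=0$ and finite area in every
slab, contrary to (P). Hence, for any $s_k\to\infty$, the maps $u(s+s_k,t)$,
translated in $a$ by $-b_k:=-f(s_k,0)$, have a subsequence converging in
$C^\infty_{\mathrm{loc}}$. By (P) and periodicity in $t$, the limit is
$(Ts,\varphi^{Tt}(y))$ with $T$ real and $\varphi^T(y)=y$.

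Suppose that $T=0$. Then the lengths of the loops $u(s_k,\cdot)$ tend to zero.
On $Z_k=[s_k,\infty)\times\R/\Z$ the energy $\CE$ tends to zero, and
$f\geq b_k-2$ for large $k$ by Lemma~\ref{lem:depth}. The area of $u$ over
$Z_k\cap\{f\leq b_k+2\}$ is therefore bounded. By Stokes' theorem
and~\eqref{eq:basic}, the flux of $u|_{Z_k}$ tends to zero uniformly on
$[b_k+1,b_k+2]$. Thus the area of $u|_{Z_k}$ in this slab tends to zero,
contrary to (M). Hence $T\neq0$.

The set of limit loops is connected, and there are finitely many closed orbits
of bounded period. So all limits have the same $T$ and cover the same orbit.

\emph{Step 2: the normal component.}
Choose coordinates $(\vartheta,z)\in\R/T_0\Z\times\R^{2n-2}$ near this orbit in
which it is $\{z=0\}$ and $X=\p_\vartheta$ along it. Then $X$ is proportional to
$\p_\vartheta+B(\vartheta,z)z$ for a matrix function $B$. The form
$dz-Bz\,d\vartheta$ identifies $T\Sigma/\R X$ with $\R^{2n-2}$; let
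$I(\vartheta,z)$ be the complex structure induced by $J_0$. The $z$-component of
$u$ solves the linear equation
$$
z_s-\vartheta_sBz+I(z_t-\vartheta_tBz)=0 .
$$
Along the subsequences of Step 1, this equation converges to $z_s={\mathbf A}z$,
where ${\mathbf A}=-I(\p_t-TB)$ with coefficients evaluated along the orbit. The
operator ${\mathbf A}$ is self-adjoint for the product
$\int\omega_\Sigma(\cdot,I\cdot)\,dt$. It is invertible because the orbit is
hyperbolic. The limit equation therefore has no non-zero bounded solution on
$\R\times\R/\Z$.

Let $m(s)=\max_t|z(s,t)|$. There is $R$ such that
$$
m(s)\leq\tfrac12\sup_{|s'-s|\leq R}m(s')\qquad\text{for all }s\geq R .
$$
Indeed, if this failed at points $s_k\geq R_k$ with $R_k\to\infty$, a
subsequence of $z(s+s_k,t)/m(s_k)$ would converge to a non-zero bounded solution
of the limit equation. It follows that $z$ decays exponentially. By elliptic
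estimates, so do its derivatives.

\emph{Step 3: the tangential component.}
We have $f_s=\alpha(v_t)$ and $f_t=-\alpha(v_s)$, and $\alpha(\p_\vartheta)=1$
when $z=0$. By Step 2, the function $w=f+i\vartheta-T(s+it)$ has $w_s+iw_t$
exponentially small with all derivatives. Moreover, $w$ is periodic in $t$ and
has bounded gradient. Expanding it in a Fourier series in $t$, we see that it
converges exponentially to a constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
\emph{Step 1: reductions.}
In a flow box for $X$, the transverse component $z$ of a curve solves
$z_s+I(u)z_t=0$. By the similarity principle, $\pi du$ either has isolated zeros
or vanishes identically. In the latter case, a finite energy sphere lies in
$\R\times O$ for an orbit $O$. This orbit is closed. Otherwise $u$ would be
given by a non-constant holomorphic function on $\dot S$ and $u^*\lambda$ would
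be exact, whereas $T\neq0$ at every puncture. Such spheres thus cover a set of
measure zero, and we disregard them.

Every finite energy sphere factors through the normalization of its image. This
is a simple proper curve finitely covered by a punctured sphere, so it is again
a finite energy sphere. It therefore suffices to consider simple ones.

\emph{Step 2: the index.}
Fix the asymptotic orbits and a small rational $\delta>0$; there are countably
many such choices. By Lemma~\ref{lem:asymp}, every finite energy sphere belongs,
for one of them, to the usual Banach manifold of maps converging to orbit
cylinders with exponential weight $\delta$.

On each end, the linearized Cauchy--Riemann operator converges to that of the
orbit cylinder. The leaves of $L$ are holomorphic, so this limit operator is
triangular in the splitting $L\oplus\xi$:
$$
\begin{pmatrix}\p_s+i\p_t&{\mathbf B}(t)\\0&\p_s-{\mathbf A}\end{pmatrix}.
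$$
The term ${\mathbf B}$ has order zero and is the only difference from the stable
case. For small $\delta$, both diagonal entries are invertible on the spaces
over $\R\times\R/\Z$ with weight $e^{\delta s}$. The triangular operator is then
invertible for any bounded ${\mathbf B}$. Thus the linearized operator is
Fredholm, and scaling ${\mathbf B}$ to zero is a homotopy through Fredholm
operators. Consequently, the expected dimension of the moduli space is given by
the standard formula
$$
\ind u=(n-3)\chi(\dot S)+2c_1(u^*\xi)
+\sum_{+}\MUCZ(\gamma)-\sum_{-}\MUCZ(\gamma).
$$
Here the sums run over the positive and the negative punctures, and all terms
are computed relative to trivializations of $\xi$ along the asymptotic orbits.

If there are punctures, use a trivialization of $u^*\xi$ over all of $\dot S$.
Then $c_1=0$, and $u^*E^s$ is a continuous map from $\dot S$ to the Lagrangian
Grassmannian. The Maslov indices of its boundary loops add up to zero, so the
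two sums cancel by Lemma~\ref{lem:maslov}. If there are no punctures, then
$c_1=0$ because $u^*\xi\cong u^*E^s\otimes\C$. Since $n\geq3$, in both cases
\begin{equation}\label{eq:index}
\ind u=(n-3)\chi(\dot S)\leq2n-6 .
\end{equation}

\emph{Step 3: transversality.}
The variations of an admissible $J$ are the $J$-antilinear endomorphisms $Y$ of
$TV$ which vanish on $L$ and outside $(-1,1)\times\Sigma$. Let $u$ be a simple
finite energy sphere meeting $(-1,1)\times\Sigma$. By Step 1, it has an
injective point in this region at which $\pi du\neq0$. At such a point,
$Y\circ du\circ j$ can be any antilinear map. The usual argument
(see~\cite[Section 3.2]{MS} and~\cite[Lecture 7]{We}) now shows that the
universal linearized operator is onto. By the Sard--Smale theorem, for a generic
admissible $J$ all these curves are regular.

For such $J$, these curves, each with one marked point, form countably many
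smooth manifolds. By~\eqref{eq:index}, their dimensions are at most
$2n-4<\dim V$. Their images under evaluation at the marked point have measure
zero. Hence almost every $x_0\in(-1,1)\times\Sigma$ lies on no finite energy
sphere.
\end{proof}

\end{document}
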